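\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ig}{Ig}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\FF{\mathbb F}
\def\Bc{\mathcal B}\def\Sc{\mathcal S}\def\Tc{\mathcal T}\def\Nc{\mathcal N}
\def\Vc{\mathcal V}\def\Ec{\mathcal E}\def\Fc{\mathcal F}\def\Qc{\mathcal Q}
\def\Vs{\mathsf V}\def\bs{\mathbf s}

\title{Shafarevich finiteness for Shimura varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A curve over a finite field can have infinitely many maps to the special fibre of a Shimura variety. We prove that these maps form only finitely many $p$-Hecke orbits, for Shimura varieties of any type and almost all primes $p$. More precisely, after a covering of bounded degree every orbit contains a map whose height is bounded linearly in the Euler characteristic of the curve. Finiteness was known for Siegel modular varieties and for generically ordinary maps.
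\end{abstract}
\maketitle

\section{Introduction}

Let $(\mathsf G,\mathsf X)$ be a Shimura datum. We fix a neat level whose image in $\mathsf G^{\rm ad}(\mathbb A_f)$ lies in a neat compact open subgroup. Let $v\mid p$ be a place of the reflex field outside a finite set specified in Section~\ref{sec:models}, let $O$ be the completed ring of integers at $v$, and let $\FF$ be its residue field. We write $\Sc$ for the integral canonical model over $O$ and $S$ for its special fibre. Let $\omega$ be the Griffiths bundle of the adjoint representation. A power of $\omega$ extends to an ample line bundle on the Baily--Borel compactification $S^*$.

For $g\in\mathsf G(\QQ_p)$, take the Zariski closure in $\Sc\times\Sc$ of the Hecke correspondence of $g$. If $\kappa\supset\FF$ is algebraically closed, these closures generate an equivalence relation on $S(\kappa)$. We call its classes \emph{$p$-Hecke orbits}.

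Let $k\supset\FF$ be a perfect field and $C$ a smooth projective geometrically connected curve over $k$, with genus $g_C$ and function field $K$. For a reduced divisor $D$ put
\[
 U=C\setminus D,\qquad \chi=\max\{0,\,2g_C-2+\deg D\}.
\]
A point $x\in S(K')$, with $K'/K$ finite, extends to a map $\bar x$ from the smooth projective curve of $K'$ to $S^*$. Its height is $\hgt(x)=\deg(\bar x^*\omega)/[K':K]$. We regard $S(U)$ as a subset of $S(\bar K)$.

\begin{theorem}\label{thm:main}
There is a constant $c$, depending only on $\Sc$, such that the following holds for all $k$, $C$ and $D$.
\begin{enumerate}
\item The $p$-Hecke orbit of every $x\in S(U)$ contains a point $x'\in S(U')$ with
\[
 \hgt(x')\le c\,\chi,
\]
where $U'$ is the normalisation of $U$ in a separable extension of $K$ of degree at most $c$.
\item If $k$ is finite, then $S(U)$ meets only finitely many $p$-Hecke orbits.
\end{enumerate}
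\end{theorem}

Part (2) is the Shafarevich conjecture for $S$ over global function fields, and part (1) replaces the Arakelov inequality. One has to pass to orbits, since composing with Frobenius makes the height of a non-constant map arbitrarily large. For $\chi=0$ the theorem says that every map is equivalent to a constant one.

The closest earlier result is due to Bakker, Shankar and Tsimerman \cite{BST2}. They prove that principally polarised abelian schemes of given dimension over $U$ are bounded up to $p$-power isogeny. For general Shimura varieties and large $p$ they prove (2) for the maps whose image meets the ordinary locus, together with a height bound depending on $U$ \cite[Thm.~1.5]{BST2}. Cheng \cite{Cheng} refines the Siegel case for ordinary and almost ordinary families. Theorem~\ref{thm:main} removes the ordinarity hypothesis from the finiteness statement, also for exceptional Shimura varieties, and its constant does not depend on the curve. In the ordinary case \cite{BST2} finds $x'$ over $U$ itself. We do not know whether the covering in (1) can be avoided in general. This makes no difference for (2).

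The proof has two parts. In Sections~\ref{sec:heights} and~\ref{sec:bounded} we view the height as a convex function on a Bruhat--Tits building, and use Frobenius descent to find a point with small height and small displacement. The finiteness theorem for affine Deligne--Lusztig varieties of Hamacher and Viehmann \cite{HV}, which builds on \cite{CN}, then leads to a height bound for $F$-crystals with $G$-structure (Theorem~\ref{thm:crystal}). This part holds for all $p$ and all Hodge types. In Section~\ref{sec:hecke} we realise enough isogenies by Hecke correspondences. Rapoport--Zink uniformisation for exceptional Shimura varieties has been announced by Lee and Madapusi (see \cite[\S1.1]{MY}), but we do not use it.

\section{Integral models and reduction to the adjoint case}\label{sec:models}

For almost all $v$ the map from $\Sc$ to the model $\Sc^{\rm ad}$ of the adjoint Shimura variety is finite \'etale, and it preserves heights. We will prove the theorem for $\Sc^{\rm ad}$ using only elements $g$ in the image of $\mathsf G^{\rm sc}(\QQ_p)$. A point in the closure of such a correspondence lifts to a discrete valuation ring of mixed characteristic. We can lift its source to $\Sc$, with prescribed reduction, and apply the correspondence there. The result is integral because $\Sc\to\Sc^{\rm ad}$ is finite. So chains of such correspondences lift to $\Sc$, and the theorem for $\Sc$ follows.

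We therefore assume that $\mathsf G$ is adjoint. Let $G$ be its reductive model over $\ZZ_p$ and $\mu$ the Hodge cocharacter. For an algebraically closed field $\kappa\supset\FF$ we put $W=W(\kappa)$ and $L=W[1/p]$, with Frobenius $\sigma$. The letter $E$ denotes a finite extension of $L$.

We use the apertures of Gardner and Madapusi \cite{GM}. Let $H$ be a smooth affine $\ZZ_p$-group with connected fibres, and let $\mu$ be a cocharacter with weights in $\{-1,0,1\}$ on $\operatorname{Lie}H$.
\begin{itemize}
\item[(A1)] The $(H,\mu)$-apertures form a stack $\BT^{H,\mu}$, functorial in $(H,\mu)$. It is the limit of smooth quasi-compact $p$-adic formal algebraic stacks $\BT_n^{H,\mu}$. The groupoid $\BT^{H,\mu}(\kappa)$ is the quotient of $H(W)p^\mu H(W)$ by $H(W)$-$\sigma$-conjugation. Here $p^\mu=\sigma(\mu)(p)$, and we normalise the sign of $\mu$ accordingly. For $\GL_n$ and weights $0,1$, apertures are $p$-divisible groups.
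\item[(A2)] An aperture over $\kappa$ has a universal deformation over a power series ring over $W$. Deformations are governed by lifts of the Hodge filtration. In particular, for reductive $H$ they are the same as those of the induced $H^{\rm ad}$-aperture.
\item[(A3)] An aperture gives an $H(\ZZ_p)$-local system on the generic fibre and an $F$-crystal with $H$-structure on the special fibre. Over a smooth base and over $O_E$, the local system is crystalline and associated with this $F$-crystal, compatibly with pullback \cite{BS,GR}. For reductive $H$, the Breuil--Kisin functor attaches to any crystalline $\rho\colon\operatorname{Gal}(\bar E/E)\to H(\ZZ_p)$ an $H(W)$-lattice in $D_{\rm cris}(\rho)$, functorially in $H$ \cite[\S1.3]{Kisin}. If $\rho$ comes from an aperture, this lattice is the crystal of its special fibre \cite{BS}.
\end{itemize}

The following properties hold for almost all $v$, and we discard the other places. The first two are due to Madapusi and Youcis \cite[\S1.1, \S1.5]{MY}. For the third see \cite[\S4]{BST2} and \cite{BST1}, which rest on the appendix of Esnault and Groechenig to \cite{PST}. The agreement of the two $F$-crystals in (S3) is provided by \cite{IKY}.
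\begin{itemize}
\item[(S1)] $\Sc$ is smooth. There is a formally \'etale map $\widehat\Sc\to\BT^{G,\mu}$ inducing the canonical $G(\ZZ_p)$-local system.
\item[(S2)] Let $R$ be a normal, flat, complete noetherian local $W$-algebra with residue field $\kappa$. A point of $\Sc(R[1/p])$ whose local system comes from an aperture over $R$ extends to a point of $\Sc(R)$ with this aperture. A point of $\Sc(E)$ extends to $O_E$ as soon as its local system is crystalline.
\item[(S3)] $\Sc$ has a log smooth compactification. The $F$-crystal $\Vc$ attached to $V=\operatorname{Lie}G$ extends to it as a logarithmic Fontaine--Laffaille module. Its Kodaira--Spencer map is injective at every point of $S$, and its Griffiths bundle $\bigotimes_i(\det\gr^i\Vc)^{\otimes i}$ is the pullback of $\omega$.
\end{itemize}

\section{Heights on the Bruhat--Tits building}\label{sec:heights}

In this section and the next, $p$ is arbitrary and $\kappa=\bar K$. Choose a smooth projective lift $(\mathcal C,\mathcal D)$ of $(C,D)$ to $W(k)$. By a crystal we mean a locally free logarithmic crystal, that is, a vector bundle on $\mathcal C$ with a quasi-nilpotent logarithmic connection. Fix a crystal $\Nc_0$ of rank $n$ and a Frobenius structure on $\Ec=\Nc_0[1/p]$. Let $(\Vs,\Phi)$ be the fibre of $\Ec$ over $L$. It contains the fibre $N_0$ of $\Nc_0$, and $\Aut(\bar K/K)$ acts semilinearly on it, commuting with $\Phi$.

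Let $K'/K$ be finite, with curve $C'$. We call a $W$-lattice $N\subset\Vs$ a \emph{crystal over $K'$} if it is the fibre of a crystal $\Nc$ on $C'$ with $\Nc[1/p]=\Ec|_{C'}$.

Let $\Lambda$ be the completed local ring of $\mathcal C$ at the generic point of $C$, and let $t\in\Lambda$ lift an element of $K\setminus K^p$. The Frobenius lift $t\mapsto t^p$ gives an embedding $\Lambda\subset W$, and $\Vs$ descends to a $\Lambda[1/p]$-space $\Vs_\Lambda$. The operator $\theta=\nabla(t\,d/dt)$ on $\Vs_\Lambda$ satisfies $\theta\Phi=p\Phi\theta$. Reflexive sheaves on $\mathcal C$ are locally free, so crystals over $K$ correspond to $\theta$-stable $\Lambda$-lattices. In particular they are preserved by sums, intersections and $\Phi$.

The rings $\sigma^{-m}(\Lambda')$, with $\Lambda'/\Lambda$ finite \'etale, are Cohen rings for the finite extensions of $K$, and their union is dense in $W$. Hence for every lattice $N$ and $m\gg0$, the lattice $\Phi^mN$ is a crystal over a separable extension $K'$. Then $N$ is a crystal over $K'^{1/p^m}$.

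From now on degrees on $C'$ are divided by $[K':K]$. If $pN\subset N'\subset N$, then $\Nc/\Nc'$ is a vector bundle on a suitable $C'$, and we put $[N:N']=\deg(\Nc/\Nc')$. By additivity of Euler characteristics and of lengths, this extends to all pairs of lattices with $[N:N'']=[N:N']+[N':N'']$. We have $[\Phi N:\Phi N']=p[N:N']$. The number $[N:pN]$ does not depend on $N$, so it is zero. Define
\[
 h(N)=\tfrac1{p-1}[N:\Phi N].
\]
Then
\begin{equation}\label{eq:h}
 h(N')-h(N)=[N:N'],\qquad h(pN)=h(N),\qquad h(\Phi N)=p\,h(N).
\end{equation}
The map $\Nc/(\Nc\cap\Nc')\to(\Nc+\Nc')^{\vee\vee}/\Nc'$ is injective with cokernel of finite length. Thus
\begin{equation}\label{eq:submod}
 h(N\cap N')+h(N+N')\le h(N)+h(N').
\end{equation}

Let $\Bc$ be the extended building of $\GL(\Vs)$. Its points are the norms $x(\sum c_ie_i)=\min_i(v_p(c_i)+a_i)$, for a basis $(e_i)$ and $a\in\RR^n$. The Euclidean metric on $\RR^n$ makes $\Bc$ a complete CAT(0) space. We write $N_x^r=\{x\ge r\}$ for the balls of $x$, identify lattices with $\ZZ$-valued norms, and put
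\[
 h(x)=\int_0^1h(N_x^r)\,dr.
\]
The graded space $\gr_x=\bigoplus_{r\in\RR/\ZZ}N_x^r/N_x^{>r}$ is the geometric generic fibre of a graded vector bundle $\Fc_x$ on some $C'$.

The tangent cone $T_x\Bc$ consists of the descending $\RR$-filtrations $\eta$ of $\gr_x$ by graded subspaces. Two filtrations have a common splitting basis, in which $\langle\eta,\xi\rangle$ and $|\eta-\xi|$ are computed from the weights. The \emph{gap} of $\eta$ at a proper non-zero step is the difference of the two adjacent weights. Subspaces of $\gr_x$ define subbundles of $\Fc_x$ on a covering, and we put $\deg\eta=\sum_uu\deg\gr^u_\eta\Fc_x$.

By \cite[Thm.~2.7]{Langer} there is a filtration $\beta_x\in T_x\Bc$ whose graded piece of weight $u$ is strongly semistable of slope $u$. A subspace $A$ has degree at most $\sum_uu\dim\gr^u_{\beta_x}A$, with equality for $A=\gr_x$. Summing over the steps of $\eta$ gives
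\begin{equation}\label{eq:HN}
 \deg\eta\le\langle\eta,\beta_x\rangle.
\end{equation}
The convexity in the next lemma is familiar for submodular functions, compare \cite{Hirai}.

\begin{lemma}\label{lem:convex}
The function $h$ on $\Bc$ is convex and non-negative. Its derivative at $x$ in the direction $\eta$ is $-\deg\eta$.
\end{lemma}
\begin{proof}
For small $\epsilon$ and $u$ in a bounded range, the ball of $x+\epsilon\eta$ of index $r+\epsilon u$ is the preimage in $N_x^r$ of the degree $r$ part of $\eta^{\ge u}$. So \eqref{eq:h} gives $h(x+\epsilon\eta)=h(x)-\epsilon\deg\eta$, and $h$ is piecewise linear on geodesics. If $\eta,\eta'$ are opposite, then $\eta^{\ge u}$ and $\eta'^{>-u}$ are complementary, so their degrees add up to at most $\deg\Fc_x$. Hence $\deg\eta+\deg\eta'\le0$, which proves convexity. With \eqref{eq:HN} we get
\[
 p^mh(x)=h(\Phi^mx)\ge h(x)-m\,|\beta_x|\,d(x,\Phi x)
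\]
for all $m\ge0$. Therefore $h(x)\ge0$.
\end{proof}

Let $Z\subset\Bc$ be the closed subcomplex of norms all of whose balls are crystals over $K$. The balls of a point of a geodesic are sums of intersections of balls of its endpoints, so $Z$ is convex. For $x\in Z$ the bundle $\Fc_x$ is defined on $C$ and has a logarithmic connection. The cone $T_xZ$ consists of the filtrations whose steps are $K$-rational and horizontal.

\begin{lemma}\label{lem:gap}
For $x\in Z$, every step $A$ of $\beta_x$ with gap greater than $\chi$ is $K$-rational and horizontal.
\end{lemma}
\begin{proof}
The subspace $A$ is defined over $K^{1/p^m}$ for some minimal $m$. Suppose $m\ge1$. On the corresponding curve, $\Omega^1$ has normalised degree $p^{-m}(2g_C-2)\le\chi$. The map $A\to(\Fc_x/A)\otimes\Omega^1$ induced by the canonical connection of the Frobenius pullback therefore vanishes for slope reasons. Cartier descent contradicts the minimality of $m$. Thus $m=0$, and the same slope argument applies to $A\to(\Fc_x/A)\otimes\Omega^1_C(D)$.
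\end{proof}

The following lemma combines Frobenius descent to $p$-connections, as in \cite{Shiho}, with the saturation of G\'erard and Levelt \cite{GL}.

\begin{lemma}\label{lem:descent}
For $x\in Z$ we have $d(\Phi^{-1}x,Z)\le n^{3/2}$.
\end{lemma}
\begin{proof}
Let $N\subset\Vs_\Lambda$ be the $\theta$-stable lattice underlying $N_x^0$. It has distance at most $\sqrt n$ from $x$. We have $\Vs_\Lambda=\bigoplus_{i=0}^{p-1}t^i\Phi\Vs_\Lambda$ and $\theta(t^i\Phi w)=t^i\Phi((i+p\theta)w)$. As $\theta$ preserves a lattice, the projector to the $i$th summand is $\lim_m(1-(\theta-i)^{(p-1)p^m})$. It preserves $N$. Hence $N=\Lambda\cdot\Phi N_1$ for a $\Lambda$-lattice $N_1$, and $N_1$ is stable under $p\theta$.

For $w\in N_1$, the $\Lambda$-module generated by all $\theta^iw$ is bounded, hence free of rank at most $n$. Its reduction modulo $p$ is a cyclic differential module, so it is spanned by $w,\dots,\theta^{n-1}w$. By Nakayama's lemma, $N_2=\sum_{i<n}\theta^iN_1$ is $\theta$-stable. Since $N_1\subset N_2\subset p^{1-n}N_1$, the claim follows.
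\end{proof}

\section{Boundedness properties of $F$-crystals}\label{sec:bounded}

In this section $G\subset\GL(V)$ is any reductive subgroup over $\ZZ_p$. The quotient $\GL(V)/G$ is affine \cite[Thm.~9.4.1]{Alper}. So we can fix a representation $V'$ of $\GL(V)$ and a vector $\bs_0\in V'$ whose orbit map is a closed immersion $\GL(V)/G\to V'$.

Let $b\in G(\QQ_{p^s})$ satisfy
\begin{equation}\label{eq:decent}
 (b\sigma)^s=\nu(p)\sigma^s\quad\text{for a cocharacter $\nu$ of $G$ over $\ZZ_{p^s}$.}
\end{equation}
Let $J=\{j\in G(L)\mid jb=b\sigma(j)\}$. Then $J\subset G(\QQ_{p^s})$, and $\nu(p)$ is a central element of $J$. Fix a real number $\delta$ and a compact set $\Omega\subset J$. A quantity is called \emph{bounded} if it has a bound depending only on $G,V,b,s,\delta,\Omega$.

\begin{theorem}\label{thm:crystal}
Let $\bs$ be a global section of $V'(\Ec)$. Suppose we are given an identification $(\Vs,\Phi,\bs)=(V_L,b\sigma,\bs_0)$ with $N_0\in G(L)\cdot V_W$ and $d(N_0,\Phi N_0)\le\delta$. Then there are a bounded constant $c$ and an element $j_0\in J$ with the following property. For every $j\in j_0\Omega$, the lattice $jV_W$ is a crystal over a separable extension of $K$ of degree at most $c$, and $h(jV_W)\le c\chi$.
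\end{theorem}

The proof is given at the end of the section. Let $T\subset G_W$ be a split maximal torus, with weights $\chi_1,\dots,\chi_n$ on $V$. Let $\Bc_G\subset\Bc$ be the union of the $G(L)$-translates of the flat $V_W+X_*(T)_\RR$. This is the image of the extended building of $G_L$ \cite{Landvogt}. It is closed, convex and stable under $\Phi^{\pm1}$. Put $Y=Z\cap\Bc_G$. This closed convex set contains $N_0$. Let $\pi\colon\Bc\to Y$ be the nearest point projection.

We first show that $\beta_x$ is tangent to $\Bc_G$. This is a form of the theorem of Ramanan and Ramanathan, see also \cite{Cornut}.

\begin{lemma}\label{lem:tangent}
For $x\in Y$ we have $\beta_x\in T_x\Bc_G$.
\end{lemma}
\begin{proof}
After changing the frame by $G(L)$, we have $x=V_W+\lambda$ with $\lambda\in X_*(T)_\RR$. Then $\gr_x=V_{\bar K}$, graded by the classes of $\chi_i(\lambda)$ in $\RR/\ZZ$. This grading is the action of a diagonalisable subgroup scheme $\Delta\subset T_{\bar K}$. The parahoric subgroup of $G(L)$ at $x$ acts on $\gr_x$ through its quotient $(G_{\bar K}^\Delta)^\circ$.

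For the norm induced by $x$, the $T$-invariant vector $\bs_0$ has norm at least $0$. Its class in degree $0$ is its reduction $\bar\bs_0\in V'_{\bar K}$. Locally on $\mathcal C$, the chain of crystals $\Nc_x^r$ has an adapted basis, because its successive quotients are vector bundles on $C$. In such a basis the coordinates of $\bs$ are regular functions up to powers of $p$. Hence $\bar\bs_0$ extends to a global section of $V'(\Fc_x)$.

By \cite[Thm.~3.23]{RR}, the piece of weight $u$ of the filtration induced by $\beta_x$ on $V'(\Fc_x)$ is semistable of slope $u$. So $\bar\bs_0$ lies in the step of weight $0$. Let $\xi$ be a cocharacter of $H=\GL(V_{\bar K})^\Delta$ splitting a positive multiple of $\beta_x$. Then $\lim_{z\to0}\xi(z)\bar\bs_0$ exists and lies in $(\GL(V)/G)_{\bar K}^\Delta$.

Taking $\Delta$-invariants of tangent spaces is exact. So the $H$-orbits in this fixed scheme are open, and hence closed. Thus the limit lies in $H\bar\bs_0$. By \cite[Thm.~3.3]{BMRT}, a limit which lies in the orbit is conjugate to the given point under the unipotent radical of the parabolic of $\xi$. We may therefore change $\xi$, keeping its filtration, so that it fixes $\bar\bs_0$. Now $\xi$ is a cocharacter of $(G_{\bar K}^\Delta)^\circ$, so it is conjugate into $T$ under the parahoric subgroup.
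\end{proof}

\begin{lemma}\label{lem:proj}
There is a constant $c_0$, depending only on $\chi_1,\dots,\chi_n$, such that
\begin{enumerate}
\item $h(\pi z)\le h(z)+c_0\chi\,d(z,Y)$ for all $z\in\Bc$,
\item $d(z,Y)\le(2c_0+1)\,d(z,\Bc_G)$ for all $z\in Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $y=\pi z$. Given $\xi\in T_y\Bc_G$ and $\epsilon\ge0$, view $\xi$ in $X_*(T)_\RR$ by means of an apartment, and order the weights so that $\chi_1(\xi)\ge\dots\ge\chi_n(\xi)$. Consider the cone defined by $\chi_1\ge\dots\ge\chi_n$ and by $\chi_i=\chi_{i+1}$ for all $i$ with $\chi_i(\xi)-\chi_{i+1}(\xi)\le\epsilon$. By Hoffman's bound, the distance to a polyhedral cone is at most a constant times the largest violation of its defining conditions. Only finitely many cones occur. We obtain $c_0$ and an element $\xi'\in T_y\Bc_G$ with $|\xi-\xi'|\le c_0\epsilon$, all of whose steps are steps of $\xi$ with gap greater than $\epsilon$. We call $\xi'$ an $\epsilon$-rounding of $\xi$.

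Let $\eta\in T_y\Bc$ be the vector pointing to $z$, of length $d(z,Y)$. Then $\langle\eta,\xi'\rangle\le0$ for all $\xi'\in T_yY=T_yZ\cap T_y\Bc_G$.

By Lemmas~\ref{lem:tangent} and~\ref{lem:gap}, a $\chi$-rounding $\beta'$ of $\beta_y$ lies in $T_yY$. A basis splitting $\eta$ and $\beta_y$ also splits $\beta'$. So Lemma~\ref{lem:convex} and \eqref{eq:HN} give
\[
 h(y)-h(z)\le\deg\eta\le\langle\eta,\beta_y\rangle\le\langle\eta,\beta'\rangle+c_0\chi|\eta|\le c_0\chi|\eta|.
\]
This is (1).

For (2), let $w\in\Bc_G$, let $\xi\in T_y\Bc_G$ point to $w$, and put $\epsilon=|\eta-\xi|$. The CAT(0) inequality gives $\epsilon\le d(z,w)$. A step of $\xi$ with gap greater than $2\epsilon$ is a step of $\eta$, and $\eta\in T_yZ$. So a $2\epsilon$-rounding $\xi'$ lies in $T_yY$. Thus $|\eta|\le|\eta-\xi'|\le(2c_0+1)\epsilon$.
\end{proof}

\begin{proposition}\label{prop:small}
There is a point $y\in Y$ with $d(y,\Phi y)$ bounded which has a ball $N$ with $h(N)\le c_1\chi$, where $c_1$ is bounded.
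\end{proposition}
\begin{proof}
The map $\Psi=\pi\circ\Phi^{-1}\colon Y\to Y$ is $1$-Lipschitz. Put $r=(2c_0+2)n^{3/2}$. For $x\in Y$ we have $\Phi^{-1}x\in\Bc_G$, so Lemmas~\ref{lem:descent} and~\ref{lem:proj} give
\[
 d(\Psi x,\Phi^{-1}x)\le r,\qquad h(\Psi x)\le h(x)/p+c_0r\chi.
\]
For $0<\epsilon<1$, the map sending $x$ to the point $(1-\epsilon)\Psi x+\epsilon N_0$ of the geodesic $[\Psi x,N_0]$ is a strict contraction of $Y$. Let $y$ be its fixed point and $\ell=d(N_0,y)$. Then
\[
 \ell=(1-\epsilon)\,d(N_0,\Psi y)\le(1-\epsilon)\bigl(d(N_0,\Psi N_0)+\ell\bigr).
\]
Hence $d(y,\Psi y)=\epsilon\ell/(1-\epsilon)\le d(N_0,\Psi N_0)$, and so $d(y,\Phi y)\le\delta+2r$.

By Lemma~\ref{lem:convex} we have $h(y)\le h(y)/p+c_0r\chi+\epsilon h(N_0)$. Thus some ball $N$ of $y$ satisfies $h(N)\le2c_0r\chi+2\epsilon h(N_0)$. Since $(p-1)h(N)\in\ZZ$, the last term can be dropped when $\epsilon$ is small.
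\end{proof}

It remains to pass from $N$ to lattices of the form $jV_W$. Let $\Vs=\bigoplus_i\Vs_i$ be the weight decomposition for $\nu$. Call a lattice $Q$ \emph{split} if $Q=\bigoplus_iQ_i$ with $Q_i\subset\Vs_i$ and $\Phi^sQ=\nu(p)Q$. The lattices $jV_W$ with $j\in J$ are split.

\begin{lemma}\label{lem:split}
\begin{enumerate}
\item Let $N$ be a crystal over $K$ and $Q$ a split lattice with $p^eQ\subset N\subset p^{-e}Q$, where $e$ is bounded. Then there are a bounded $m$ and a split lattice $N'$ with $p^eQ\subset N'\subset p^{-e}Q$, such that $h(N')\le m\,h(N)$ and $\Phi^mN'$ is a crystal over $K$.
\item Let $Q,Q'$ be split with $pQ\subset Q'\subset Q$. Then $h(Q')\le p^sh(Q)$. If $Q$ is a crystal over a separable extension of $K$, then so is $\Phi^sQ'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $l=2e+n$. For each weight $i$ of $\nu$ put $\Phi_i=p^{-i}\Phi^s$ and $P_i=\Phi_i^lN\cap\Phi_i^{-l}N$. For $0\le a<n$ we have
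\[
 p^eQ_i\subset\Phi_i^aP_i\subset p^{-e}Q_i+p^eQ.
\]
So $N'=\sum_i\sum_{a<n}\Phi_i^aP_i$ lies between $p^eQ$ and $p^{-e}Q$ and is graded. Its $i$th part is $\sum_{a<n}\Phi_i^a\operatorname{pr}_i(P_i)$. The cyclic module argument of Lemma~\ref{lem:descent} shows that this part is $\Phi_i$-stable, compare \cite[Prop.~2.17]{RZ}. As $\Phi_i$ has slope $0$ on $\Vs_i$, the lattice $N'$ is split. The height bound follows from \eqref{eq:h}, \eqref{eq:submod} and $h\ge0$. Finally, $\Phi^{sl}N'$ is built from crystals over $K$ by sums and intersections.

(2) Choose an apartment adapted to $Q$, $Q'$ and the grading. It contains an affinely parametrised strip $x(u,r)$, $0\le u\le1$, $r\in\RR$, with $x(0,0)=Q$, $x(1,0)=Q'$ and $\Phi^sx(u,r)=x(u,r+1)$. The function $h$ is affine on $[Q,Q']$, and $x(\frac12,1)$ is the midpoint of $x(0,2)$ and $x(1,0)$. Convexity gives
\[
 p^s\bigl(h(Q)+h(Q')\bigr)\le p^{2s}h(Q)+h(Q'),
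\]
that is, $h(Q')\le p^sh(Q)$.

The norms whose balls are crystals over separable extensions form a convex set. It contains $x(1,m)$ for all large integers $m$. If it contains $x(0,0)$, it thus contains $x(\frac1m,1)$. One of the balls of this norm is $\Phi^sQ'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crystal}]
Take $y$ and $N$ as in Proposition~\ref{prop:small}. The point $y$ has bounded distance from $gV_W$ for some $g\in G(L)$. Then $g^{-1}b\sigma(g)$ lies in a fixed closed bounded union of $G(W)$-double cosets. By \cite[Thm.~1.2]{HV}, the corresponding affine Deligne--Lusztig variety is locally perfectly of finite type, and $J$ has finitely many orbits on its irreducible components. So it is covered by the $J$-translates of a quasi-compact closed subscheme, and this remains true for $\bar K$-valued points. Hence $d(N,j_1V_W)$ is bounded for some $j_1\in J$.

Apply Lemma~\ref{lem:split}(1) with $Q=j_1V_W$ to obtain $N'$. Let $j\in j_1\Omega$. The split lattices $jV_W+p^iN'$ lead from a multiple of $N'$ to $jV_W$ in a bounded number of steps as in Lemma~\ref{lem:split}(2). So there is a bounded $m$, independent of $j$, such that $\Phi^{sm}(jV_W)=\nu(p)^mjV_W$ is a crystal over a separable extension and has height at most a bounded multiple of $\chi$.

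The group $\Aut(\bar K/K)$ fixes $N$ and permutes the split lattices. Split lattices come from lattices in $V\otimes\QQ_{p^s}$, so a ball of bounded radius contains a bounded number of them. Galois descent now bounds the degree of the extension. Take $j_0=\nu(p)^mj_1$.
\end{proof}

\section{Hecke correspondences}\label{sec:hecke}

We return to the setting of Section~\ref{sec:models}. For $g\in G(\QQ_p)$ let $T_g$ be the Hecke correspondence in characteristic $0$, and let $\Tc_g$ be the normalisation of $\Sc\times\Sc$ in $T_g$, with projections $q_1,q_2$. Both projections are proper. Indeed, a closed point in the special fibre of the closure of $T_g$ in the product of $\Sc$ and a compactification lifts to some $O_E$, and by (S2) the lift does not meet the boundary.

For $x\in S(\kappa)$ let $\Vc_x\subset\Vs_x$ be the fibres of $\Vc$ and $\Vc[1/p]$. Every $z\in\Tc_g(\kappa)$ lifts to some $\tilde z\in\Tc_g(O_E)$. On $T_g$ the two pullbacks of the $G(\QQ_p)$-local system are identified. Applying $D_{\rm cris}$ at $\tilde z$, we get an isomorphism $\phi_z\colon\Vs_{q_1z}\to\Vs_{q_2z}$ of isocrystals with $G$-structure.

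We recall that restriction to the generic point is fully faithful on logarithmic $F$-isocrystals on a curve. This is due to de Jong \cite{dJ2} and Kedlaya \cite{Ked1}, \cite[Thm.~6.4.5]{Ked2}. Note that the Frobenius structure forces the residues to be nilpotent.

\begin{lemma}\label{lem:phi}
The map $\phi_z$ is independent of $\tilde z$. In particular it is compatible with automorphisms of $\kappa$ over $\FF$. If $\kappa=\bar K$, it comes from an isomorphism of logarithmic $F$-isocrystals on a finite covering of $C$.
\end{lemma}
\begin{proof}
By (A3), the flat bundle of $\Vc$ on the rigid generic fibre is $D_{\rm dR}$ of the local system. So there is a horizontal isomorphism $\Theta\colon q_1^*\Vc[1/p]\to q_2^*\Vc[1/p]$ on the smooth rigid generic fibre of $\widehat\Tc_g$. On the tube of $z$ over $L$, both sides are trivialised by parallel transport. The matrix of $\Theta$ is then locally constant, and its value at $\tilde z$ is $\phi_z$, which has entries in $L$. The tube is connected because $\Tc_g\otimes W$ is normal \cite[Lemma~7.3.5]{dJ1}. This proves independence.

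Let $\kappa=\bar K$. The union $\Lambda_\infty\subset W$ of the Cohen rings of Section~\ref{sec:heights} is dense and henselian. By Krasner's lemma, $O_E=W[\varpi]$ for a root $\varpi$ of an Eisenstein polynomial over $\Lambda_\infty$. Since $T_g$ is smooth, we may move $\tilde z$ slightly so that it is defined over $\Lambda'[\varpi]$, where $\Lambda'$ is the Cohen ring of a finite extension $K'$. Lift $q_1z$ and $q_2z$ to $y_1,y_2\in\Sc(\Lambda')$. Then $\phi_z$ is composed of $\tilde z^*\Theta$ and the Taylor isomorphisms between $y_i$ and $q_i\tilde z$. These three maps are defined over $\Lambda'[\varpi][1/p]$ and are horizontal for its continuous derivations over $W(k)$. As $\phi_z$ is also defined over $L$, it is defined over $\Lambda'[1/p]$. So it is an isomorphism of $F$-isocrystals over $K'$, and it extends by full faithfulness.
\end{proof}

Fix a maximal torus $T$ in a Borel subgroup of $G$ over $\ZZ_p$. Let $\lambda$ be a cocharacter of $T$ over $\ZZ_p$ and put $a=\lambda(p)$. Let $P_a$ be the parabolic subgroup on whose Lie algebra $\lambda$ has weights $\le0$. Then $\alpha(u)=a^{-1}ua$ is an endomorphism of the $\ZZ_p$-group $P_a$. Below, $\mu'\in X_*(T)$ denotes a conjugate of $\mu$.

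\begin{lemma}\label{lem:parabolic}
Let $x\in S(\kappa)$ and let $\Qc$ be a reduction of its aperture to $(P_a,\mu')$. Every lift of $\Qc$ to $O_E$ determines a point of $\Tc_a(O_E)$. All these points have the same reduction $z$, and $q_1z=x$. If $\iota\colon V_W\to\Vc_x$ comes from a trivialisation of $\Qc$, then $\phi_z\iota a$ is an isomorphism $V_W\to\Vc_{q_2z}$ respecting $G$-structures.
\end{lemma}
\begin{proof}
Let $\widetilde\Qc$ be the universal deformation of $\Qc$, over the power series ring $R$. By (S1) it gives a point of $\Sc(R)$. Over $R[1/p]$ its local system is reduced to $P_a(\ZZ_p)\subset G(\ZZ_p)\cap aG(\ZZ_p)a^{-1}$. This defines a point of $T_a(R[1/p])$. The local system of its second projection comes from the aperture $\alpha_*\widetilde\Qc$. By (S2) and the normality of $R$, the point extends to $\Tc_a(R)$. Let $z$ be its reduction. The last assertion follows by applying (A3) to the isomorphism $a\colon\alpha^*V[1/p]\to V[1/p]$ of representations of $P_a$.
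\end{proof}

Our next aim is to move any point into one of finitely many central leaves. Let $M$ be a standard Levi subgroup. The double coset $M(W)p^{\mu'}M(W)$ contains an element $b$ representing an element of length zero in the Iwahori--Weyl group of $M$. We take $b$ to be the product of a Tits lift and the value at $p$ of a cocharacter. Then $b$ is basic in $M$ and satisfies \eqref{eq:decent} for suitable $s$. We call $(M,b)$ a \emph{standard pair} if $b$ is superbasic in $M$. There are finitely many standard pairs. Fix one $s$ which works for all of them, such that $\FF'=\FF_{p^s}$ contains $\FF$ and $G$ splits over $\QQ_{p^s}$.

We use two known facts. First, every $\sigma$-conjugacy class of $G$ contains a superbasic element of a standard Levi subgroup $M$. In that case $M^{\rm ad}$ is a product of unramified Weil restrictions of groups $\operatorname{PGL}_{n_i}$, and the $\sigma$-centraliser in $M$ is anisotropic modulo the centre \cite[\S3.1]{CKV}. Second, there is an $n_0$ depending only on $(G,\mu)$ such that multiplying an element of $G(W)p^\mu G(W)$ by an element congruent to $1$ modulo $p^{n_0}$ does not change its $G(W)$-$\sigma$-conjugacy class \cite[Main Thm.~A]{Vasiu}. Consequently the locus $S_b\subset S_{\FF'}$ where the aperture is geometrically isomorphic to $b$ is a fibre of a map to some $\BT_n^{G,\mu}$. In particular it is constructible.

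\begin{proposition}\label{prop:leaf}
There is a constant $c_2$ with the following property. For every field $K\supset\FF$ and $x\in S(K)$ there are an extension $K_1\supset K\FF'$ of degree at most $c_2$ over $K$, a standard pair $(M,b)$, and points $z_i\in\Tc_{g_i}(K_1)$, $i=1,2$, such that
\[
 q_1z_1=x,\qquad q_2z_1=q_1z_2,\qquad q_2z_2\in S_b.
\]
Here $g_1,g_2$ lie in the image of $G^{\rm sc}(\QQ_p)$.
\end{proposition}

We need to lift isogenies, for which we count equations as Deligne does for K3 surfaces \cite{Deligne}.

\begin{lemma}\label{lem:lift}
Let $X,X'$ be $p$-divisible groups over $\kappa$ with actions of $\ZZ_{p^f}$ of the same signature. Then every $\ZZ_{p^f}$-linear isogeny $X\to X'$ lifts, together with $X$, $X'$ and the actions, to some $O_E$.
\end{lemma}
\begin{proof}
Let $\mu_X$ be the dominant cocharacter given by the signature, $\varrho$ the half-sum of the positive roots, and $d=\langle2\varrho,\mu_X\rangle$. The deformation rings $R_X$ and $R_{X'}$ are power series rings over $W$ in $d$ variables. The deformation ring of the isogeny is $R=(R_X\hat\otimes R_{X'})/I$. By Grothendieck--Messing theory, the obstruction to lifting it modulo $\mathfrak mI$ is a $\ZZ_{p^f}$-linear map from the Hodge filtration of $X$ to the Lie algebra of $X'$. Its $d$ entries generate $I/\mathfrak mI$. Hence $\dim R\ge d+1$.

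The ring $R/p$ is a completed local ring of the projective scheme over $\Spec R_X/p$ which parametrises the kernels of such isogenies of the given degree. By \cite{Hamacher}, the Newton stratum in $\Spec R_X/p$ with Newton point $\nu'$ has dimension at most $\langle\varrho,\mu_X+\nu'\rangle$, and the corresponding Rapoport--Zink space has reduced dimension at most $\langle\varrho,\mu_X-\nu'\rangle$. The latter bounds the fibres over the stratum. Thus $\dim R/p\le d$. So $R[1/p]\neq0$, and a maximal ideal of this ring gives the lift.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:leaf}]
It is enough to find $z_1,z_2$ when $K=\kappa$ is algebraically closed. Indeed, the pairs $(z_1,z_2)$ with $q_2z_2\in S_b$ form a constructible set in the special fibre of $\Tc_{g_1}\times_\Sc\Tc_{g_2}$ over $\FF'$. If the images of these sets cover $S$, then finitely many do. Noetherian induction then gives a quasi-finite surjective multisection, whose degree bounds $c_2$.

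Let $x\in S(\kappa)$. Choose $M$ in which its $\sigma$-conjugacy class is superbasic. Choose a cocharacter $\lambda$ over $\ZZ_p$ with centraliser $M$ which lifts to $G^{\rm sc}$, and put $P=P_{\lambda(p)}$. By the Iwasawa decomposition, the aperture of $x$ is given by an element $um\in P(L)$ with $u$ in the unipotent radical and $m\in M(L)$ superbasic. Since $\mu$ is minuscule, the Bruhat decomposition gives
\[
 P(L)\cap G(W)p^\mu G(W)=\bigcup_{\mu'}P(W)p^{\mu'}P(W).
\]
So the aperture reduces to some $(P,\mu')$. Apply Lemma~\ref{lem:parabolic} to a high power $a$ of $\lambda(p)$. We get $z_1$ such that the aperture of $x_1=q_2z_1$ is given by $(a^{-1}ua)m$, and hence by $m\in M(W)p^{\mu'}M(W)$.

Let $b$ be the element of length zero in this double coset. Both $m$ and $b$ are basic with the same image in $\pi_1(M)$. So $b=y^{-1}m\sigma(y)$ for some $y\in M(L)$, and $(M,b)$ is a standard pair. The image of $y$ in $\pi_1(M)$ is $\sigma$-invariant, and the $\sigma$-centraliser of $b$ in $M(L)$ surjects onto $\pi_1(M)^\sigma$. We may thus assume $y\in y_0M(W)$ with $y_0\in M^{\rm sc}(L)$.

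Let $H$ be the product of Weil restrictions of the $\GL_{n_i}$ with $H^{\rm ad}=M^{\rm ad}$ and $H^{\rm der}=M^{\rm sc}$. Lift the image of $m$ in $M^{\rm ad}(L)$ to $m_H\in H(L)$ with Hodge weights $0,1$. Then $m_H$ and $y_0^{-1}m_H\sigma(y_0)$ define $p$-divisible groups $X,X'$ with endomorphisms and equal signature. The element $y_0$ is a quasi-isogeny between them, of height zero on each factor. Lift it to $O_E$ by Lemma~\ref{lem:lift}.

By (A2) the lift of $X$ determines a lift of the $M$-aperture $m$, and by (S1) a lift $\tilde x_1$ of $x_1$. Let $\rho$ be its Galois representation, with values in $M(\ZZ_p)$. The two Tate modules differ by some $g\in M^{\rm sc}(\QQ_p)$. The images of $g^{-1}\rho g$ in $M^{\rm ad}$ and $M^{\rm ab}$ are integral. As $M\to M^{\rm ad}\times M^{\rm ab}$ is finite, $g^{-1}\rho g$ has values in $M(\ZZ_p)$. So $g$ defines a Hecke translate of $\tilde x_1$ over $E$. It is crystalline, so by (S2) we obtain a point of $\Tc_g(O_E)$. Let $z_2$ be its reduction.

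By (A3), the crystal of $q_2z_2$ is induced by a coset in $M(L)/M(W)$. This coset has the same image as $y_0$ for $M^{\rm ad}$, and trivial image for $M^{\rm ab}$. It is therefore $yM(W)$, and $q_2z_2\in S_b$.
\end{proof}

Now fix a standard pair $(M,b)$. Let $J$ be as in Section~\ref{sec:bounded} and put $\Gamma=J\cap G(W)$. Let $\Ig(\kappa)$ be the set of pairs $\xi=(x,\iota)$, where $x\in S(\kappa)$ and $\iota\colon(V_W,b\sigma)\to\Vc_x$ is an isomorphism of $F$-crystals with $G$-structure. The group $\Gamma$ acts on the right. We say that a map $\xi\mapsto\xi\cdot j=(x',\iota')$ \emph{realises} $j\in J$ if it commutes with $\Aut(\kappa/\FF')$ and if $x$ is joined to $x'$ by a chain of points of the $\Tc_g$, with $g$ from $G^{\rm sc}(\QQ_p)$, whose composite isomorphism $\phi$ satisfies $\iota'=\phi\iota j$. The following is a substitute for the action of $J$ on Igusa varieties known in the PEL case \cite{Mantovan}.

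\begin{proposition}\label{prop:igusa}
There are a subset $\Sigma\subset J$, a compact set $\Omega\subset J$ and an open subgroup $\Gamma'\subset\Gamma$, independent of $\kappa$, with the following properties. Every translate $j_0\Omega$ meets $\Sigma$. Every $j\in\Sigma$ has a realisation such that
\begin{equation}\label{eq:equiv}
 (\xi\gamma)\cdot j=(\xi\cdot j)(j^{-1}\gamma j)
\end{equation}
for all $\xi\in\Ig(\kappa)$ and $\gamma\in\Gamma'\cap j\Gamma j^{-1}$.
\end{proposition}
\begin{proof}
Let $A\subset J$ consist of the $\lambda(p)$ for the central cocharacters $\lambda$ of $M$ over $\ZZ_p$ which lift to $G^{\rm sc}$. Let $a\in A$. A pair $\xi=(x,\iota)$ defines a reduction of the aperture of $x$ to $M$, hence to $P_a$. With $z$ as in Lemma~\ref{lem:parabolic}, put $\xi\cdot a=(q_2z,\phi_z\iota a)$. This realises $a$. A lift of the $M$-aperture can be used for both $a$ and $a^{-1}$, and $\alpha$ is the identity on $M$. Therefore $(\xi\cdot a)\cdot a^{-1}=\xi$.

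For $\gamma\in\Gamma\cap P_a(W)$, the pairs $\xi$ and $\xi\gamma$ define the same reduction to $P_a$, and so the same $z$. Thus \eqref{eq:equiv} holds for $j=a$ and such $\gamma$. Applying this to $a^{-1}$, we see that it also holds for $\gamma\in a(\Gamma\cap P_{a^{-1}}(W))a^{-1}$.

Let $\Gamma_1\subset\Gamma$ be the kernel of reduction modulo $p$, and let $\gamma\in\Gamma_1\cap a\Gamma a^{-1}$. Write $\gamma=u^-u$ with $u\in P_a(W)$ and $u^-$ in the opposite unipotent radical. This decomposition is unique and $b\in M(L)$, so both factors lie in $\Gamma$. Since $a^{-1}\gamma a$ and $a^{-1}ua$ are integral, so is $a^{-1}u^-a$. Hence \eqref{eq:equiv} holds for $j=a$ and all $\gamma\in\Gamma_1\cap a\Gamma a^{-1}$.

By composing, every element $w$ of the group $J'$ generated by $\Gamma$ and $A$ has a realisation which satisfies \eqref{eq:equiv} on some open subgroup of $\Gamma$. As $b$ is superbasic, $J_M=J\cap M(L)$ is a minimal Levi subgroup of $J$, and $A$ is central and cocompact in $J_M$. The group $J'$ is open and contains $A$, so it contains all relative root groups. Therefore $J=J'J_M$.

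By the Cartan decomposition, $J=\Omega_0A\Omega_0$ with $\Omega_0$ compact. Cover $\Omega_0$ by finitely many sets $\Gamma w_im_i$ with $w_i\in J'$ and $m_i\in J_M$. Put
\[
 \Sigma=\bigcup_i\Gamma w_iA,\qquad \Omega=\bigcup_i(m_i\Omega_0)^{-1}.
\]
Then $J=\Sigma\Omega^{-1}$. Choose $\Gamma'$ open and normal in $\Gamma$ such that, for all $i$, equation \eqref{eq:equiv} holds for $w_i$ on $\Gamma'$ and $w_i^{-1}\Gamma'w_i\subset\Gamma_1$. For $j=\gamma_0w_ia\in\Sigma$, the realisation $\xi\cdot j=((\xi\gamma_0)\cdot w_i)\cdot a$ has the required property.
\end{proof}

\section{Curves in Shimura varieties}

We first compare the two heights. Let $x\in S(K')$ with $K'/K$ finite, let $\Nc$ be the pullback to $C'$ of the logarithmic $F$-crystal in (S3), and let $N$ be its geometric generic fibre. The Hodge weights are $-1,0,1$. By strong divisibility, $\Nc/(\Nc\cap\Phi\Nc)$ and $\Phi\Nc/(\Nc\cap\Phi\Nc)$ are the Frobenius pullbacks of $\gr^1$ and $\gr^{-1}$ of $\Nc/p$. Hence
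\begin{equation}\label{eq:heights}
 (p-1)\,h(N)=p\,\hgt(x).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All bounds in this proof depend only on $\Sc$. Let $x\in S(U)$, and let $\Nc_0$ be the pullback of $\Vc$ to $(C,D)$. Its $G$-structure gives a Frobenius invariant horizontal section $\bs$ of $V'(\Ec)$ over $U$, which extends to $(C,D)$ by full faithfulness. The distance $d(N_0,\Phi N_0)$ depends only on $\mu$.

Take $K_1$, $(M,b)$ and $z_1,z_2$ as in Proposition~\ref{prop:leaf}, and choose $\xi=(q_2z_2,\iota)\in\Ig(\bar K)$. We identify $(\Vs,\Phi,\bs)$ with $(V_L,b\sigma,\bs_0)$ by $\iota^{-1}\phi_{z_2}\phi_{z_1}$. Apply Theorem~\ref{thm:crystal} with the set $\Omega$ of Proposition~\ref{prop:igusa}. We find $j\in\Sigma$ such that $jV_W$ is a crystal over a separable extension of $K$ of bounded degree, with height at most a bounded multiple of $\chi$.

Let $x'\in S(\bar K)$ be the point underlying $\xi\cdot j$. It lies in the $p$-Hecke orbit of $x$. By Lemma~\ref{lem:phi}, the logarithmic $F$-crystal of $x'$ is isomorphic to that of $jV_W$ on a finite covering of $C$. So \eqref{eq:heights} gives the bound for $\hgt(x')$.

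Next we bound the number of conjugates of $x'$. For $\tau\in\Aut(\bar K/K_1)$ write $\tau\xi=\xi\gamma_\tau$. Since $J\subset G(\QQ_{p^s})$, the map $\tau\mapsto\gamma_\tau$ is a homomorphism to $\Gamma$. By Lemma~\ref{lem:phi}, $\tau$ maps the lattice $jV_W\subset\Vs$ to $\gamma_\tau jV_W$. Thus the $\tau$ with $\gamma_\tau\in\Gamma'\cap j\Gamma j^{-1}$ form a subgroup of bounded index in $\Aut(\bar K/K)$. By \eqref{eq:equiv} this subgroup fixes $x'$.

We claim that $x'$ is separable over $K$. Otherwise $K^{\rm sep}(x')=(K^{\rm sep})^{1/p^e}$ with $e\ge1$. Frobenius pullback is fully faithful on $F$-isocrystals, so the above isomorphism of $F$-crystals is defined over this field. As $jV_W$ is a crystal over $K^{\rm sep}$, the $F$-crystal $x'^*\Vc$ is a Frobenius pullback. The Hodge filtration is determined by the $F$-crystal, so it is also a Frobenius pullback, and hence horizontal. By (S3) the differential of $x'$ vanishes. Then $x'$ is defined over $(K^{\rm sep})^{1/p^{e-1}}$, a contradiction.

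So $K(x')/K$ is separable of bounded degree. Since the maps $q_1$ are proper, $x'$ extends to the normalisation $U'$ of $U$ in $K(x')$. This proves (1).

If $k$ is finite, then $K$ is a global field. By Northcott's theorem, $S^*(\bar K)$ has only finitely many points of bounded degree and bounded height. Hence (1) implies (2).
\end{proof}

\end{document}
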